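\documentclass[12pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\lcm}{\operatorname{lcm}}

\title{On the non-vanishing of $p$-adic heights\\ for infinitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the canonical $p$-adic height of a fixed rational point on an elliptic curve as the prime $p$ varies.
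We prove that it is non-zero at infinitely many ordinary primes for $100\%$ of the curves with a marked point, and that Schneider's non-degeneracy conjecture holds at infinitely many primes for infinitely many curves of rank one without complex multiplication.
The same argument gives, unconditionally, infinitely many elliptic non-Wieferich primes for $100\%$ of the marked curves.
\end{abstract}

\section{Introduction}

The canonical $p$-adic height on an elliptic curve $E$ over $\Q$, at a prime $p\ge5$ of good ordinary reduction, was constructed by Schneider~\cite{Sch} and by Mazur and Tate~\cite{MT83}. It is the quadratic form $h_p\colon E(\Q)\to\Q_p$ given by
\begin{equation}\label{eq:height}
h_p(Q)=\log_p\frac{\sigma_p(Q)}{d(Q)}
\end{equation}
on the points $Q\ne O$ which reduce to $O$ modulo $p$ and to a non-singular point modulo every prime. Here $\sigma_p$ is the $p$-adic sigma function~\cite{MT91}, $d(Q)^2$ is the denominator of $x(Q)$, and $\log_pp=0$. See~\cite{MST} for an account, in which \eqref{eq:height} is divided by $p$. Schneider's conjecture asserts that $h_p$ is non-degenerate on $E(\Q)\otimes\Q$. In analytic rank one this is equivalent, by Perrin-Riou's formula~\cite{PR}, to the simplicity of the central zero of the $p$-adic $L$-function.

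For curves with complex multiplication, Bertrand~\cite{Ber} proved that a point of infinite order has non-zero height; see Burungale and Disegni~\cite{BD} for CM abelian varieties. Without complex multiplication, even the non-triviality of $h_p$ is open in general (see the introduction of~\cite{AKS}). It can be checked numerically for a given curve and a given prime, and Wuthrich~\cite{Wut} showed that, for fixed $p$, the height of a section of a family is locally analytic in the parameter. To our knowledge, no curve without complex multiplication was known to have $h_p\ne0$ for infinitely many ordinary primes.

There is a parallel question for the logarithm. Let $N_p=\#E(\F_p)$. Silverman~\cite{Sil88} calls $p$ a Wieferich prime for $P\in E(\Q)$ if $N_pP\equiv O\pmod{p^2}$. Assuming the $abc$-conjecture, he proved that a point of infinite order has infinitely many non-Wieferich primes when $j(E)$ is $0$ or $1728$. K\"uhn and M\"uller~\cite{KM} treated all curves under the uniform $abc$-conjecture for number fields. We know of no unconditional example in the literature.

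For the multiplicative group the situation changed very recently. Matsusaka~\cite{Mat} introduced a determinant method for the non-vanishing of Bernoulli numbers modulo $p$, and Bachmann~\cite{Bac} used it to prove that $2^{p-1}\not\equiv1\pmod{p^2}$ infinitely often. The principle, which we take from them, is that an integer matrix of small rank modulo many primes has no small non-zero minors of large order. Their matrices are built for particular sequences, and the contradiction comes from a comparison of numerical constants.

In this article we apply the principle to many fibres $t=c$ of a family of elliptic curves at once. We include $c$ among the variables of an interpolation determinant. In characteristic $0$ it is independent of $t$, but modulo $p$ it equals $t^p$ to high order at every integer $c$. This produces a drop in rank large enough that no comparison of constants is needed. We obtain a sieve which remains valid when the primes are arbitrarily large compared with the fibres. It answers both questions for $100\%$ of the curves with a marked point (Theorem~\ref{thm:main}), and gives curves of rank one without complex multiplication which satisfy Schneider's conjecture at infinitely many primes (Theorem~\ref{thm:rankone}).

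\section{Two conditions on a prime, Schneider and Silverman}

By a \emph{marked curve} we mean a curve
\[
E\colon\ y^2=f(x)=x^3+ax^2+bx+e^2\qquad(a,b,2e\in\Z,\ \ e\disc f\ne0)
\]
together with the point $P=(0,e)$. Reductions and division polynomials $\psi_m$ refer to the integral model $y^2+2ey=x^3+ax^2+bx$. Apart from the negligible case $e=0$, this is the family $F_1$ of Bhargava and Ho~\cite{BH}, and we order it as they do, by $\max(|a|^6,|2e|^4,|b|^3)$. Densities of sets of primes are taken relative to all primes.

\begin{definition}
For a marked curve $E$, let $\mathcal H(E)$ be the set of primes $p\ge5$ of good ordinary reduction with $\ord_ph_p(P)=1$. Let $\mathcal W(E)$ be the set of primes of good reduction with $N_pP\not\equiv O\pmod{p^2}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\delta>0$. For $100\%$ of the marked curves $E$, each of the sets $\mathcal H(E)$ and $\mathcal W(E)$ has upper density at least $1-\delta$.
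\end{theorem}

This theorem does not control the rank of $E(\Q)$. The next one does.

\begin{theorem}\label{thm:rankone}
Let $\delta>0$. Among the marked curves
\begin{equation}\label{eq:rankone}
y^2=x^3+c(4n^2-c)x+(2nc)^2\qquad(c,n\in\Z_{>0})
\end{equation}
there are infinitely many, with distinct $j$-invariants, which have rank one, have no complex multiplication, and for which $\mathcal H(E)$ has upper density at least $1-\delta$. In particular, if $\delta<1$, each of them satisfies Schneider's conjecture at infinitely many primes.
\end{theorem}

The proofs are completed in Section~\ref{sec:count}. We first express the two conditions by three Coleman integrals. Let $\Omega$ be the space spanned by the forms $q(x)\,dx/(xy^{2k+1})$, with $q$ a polynomial and $k\ge0$, and put
\[
\omega_0=\frac{e\,dx}{xy},\qquad\omega_1=\frac{dx}{y},\qquad\omega_2=\frac{x\,dx}{y}.
\]
Every $\alpha\in\Omega$ is uniquely of the form $\alpha_0\omega_0+\alpha_1\omega_1+\alpha_2\omega_2+dG$, with constants $\alpha_i$ and a rational function $G$ which is regular at $P$ and odd under $y\mapsto-y$. We write
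\[
[\alpha]=(\alpha_0,\alpha_1,\alpha_2,G(P)),
\]
and number these coordinates from $0$ to $3$.

\begin{definition}
Let $p\ge5$ be a prime not dividing $e\disc f$. For $\alpha\in\Omega$, let $I(\alpha)$ be the constant term at $P$ of the odd Coleman primitive of $\alpha$, expanded in $x$ and $\log_px$. Put $I_j=I(\omega_j)$ and
\[
\xi_0=I_0/p,\qquad\xi_1=I_1/p,\qquad\xi_2=I_2.
\]
\end{definition}

Thus $I(\alpha)=\alpha_0I_0+\alpha_1I_1+\alpha_2I_2+G(P)$. We shall see in Lemma~\ref{lem:main} that the $\xi_j$ lie in $\Z_p$ when $p$ is large and $p\nmid N_p$. Since $I_1$ is twice the elliptic logarithm of $P$, for such $p$ we have
\begin{equation}\label{eq:wieferich}
p\in\mathcal W(E)\iff\xi_1\not\equiv0\pmod p.
\end{equation}

Suppose that $P$ has infinite order. Choose $m\ge1$ such that $mP$ has non-singular reduction at every prime, and put
\[
\rho=\bigl|\psi_m(P)/d(mP)\bigr|^{1/m^2}\in\Q^\times\otimes\Q.
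\]
This does not depend on $m$. Its exponent at a prime $\ell$ is $\frac1{12}\ord_\ell(16\disc f)$ minus the N\'eron local height of $P$, measured in units of $\log\ell$. By the standard description of local heights \cite[Chapter~VI]{Sil94}, this exponent vanishes when $P$ is non-singular modulo $\ell$, that is, when $\ell\nmid\gcd(2e,b)$. It takes only finitely many values when $\ell$ is fixed and $\ord_\ell(16\disc f)$ is bounded.

\begin{proposition}\label{prop:height}
Let $P$ have infinite order, and let $p\ge5$ be an ordinary prime not dividing $e\disc f$. Then, for some $\gamma\in\Z_p$,
\[
-4h_p(P)=I_0+\tfrac12I_1I_2+\tfrac\gamma2I_1^2+\log_p(4e^2/\rho^4).
\]
\end{proposition}

\begin{proof}
Put $\omega=dx/2y$. By Balakrishnan and Besser \cite[Section~4]{BB}, $\log_p\sigma_p$ extends to an even Coleman function $\tau$ on $E\setminus\{O\}$ with
\[
d\tau=\zeta\omega,\qquad d\zeta=-(x+\gamma)\omega.
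\]
Here $\zeta$ is odd, and $\gamma\in\Z_p$ is the constant in the differential equation of $\sigma_p$ \cite[Theorem~1.3]{MST}. The identity $\tau(mQ)=m^2\tau(Q)+\log_p\psi_m(Q)$ holds near $O$ by~\cite{MT91}, hence everywhere by the identity principle for Coleman functions. Therefore $h_p(P)=\tau(P)+\log_p\rho$.

Consider the odd function $F(Q)=\tau(Q-P)-\tau(Q+P)$. The addition law gives $x(Q+P)-x(Q-P)=-4ey/x^2$, where $Q=(x,y)$. So $\zeta(Q-P)-\zeta(Q+P)-2e/x$ has differential zero, and its value at $O$ is $-2\zeta(P)$. Hence $dF=\omega_0-\zeta(P)\omega_1$. As $\zeta(P)=-\frac12(I_2+\gamma I_1)$, we get
\[
I(dF)=I_0+\tfrac12(I_2+\gamma I_1)I_1.
\]
On the other hand, $\tau(Q-P)=\log_p(x/2e)+O(x)$ near $P$, and $\tau(2P)=4\tau(P)+\log_p2e$. Thus $I(dF)=-4\tau(P)-2\log_p2e$, and the formula follows.
\end{proof}

Consequently, if $p$ is ordinary, sufficiently large, and does not divide $N_p$, then
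\begin{equation}\label{eq:schneider}
p\in\mathcal H(E)\iff\xi_0+\tfrac12\xi_1\xi_2+\tfrac1p\log_p(4e^2/\rho^4)\not\equiv0\pmod p.
\end{equation}

\begin{remark}
For $y^2+y=x^3-x$ and $p=5$, the congruences \eqref{eq:cartier} below give $(\xi_0,\xi_1,\xi_2)\equiv(2,1,0)$. Hence $h_5(P)\equiv10\pmod{25}$, which agrees with \eqref{eq:height} applied to $8P=(21/25,-69/125)$.
\end{remark}

\section{A sieve for large primes, Shidlovskii}

This section is independent of elliptic curves. For a set $\mathcal P$ of primes, write $\theta(\mathcal P,X)$ for the sum of $\log p$ over the primes $p\le X$ in $\mathcal P$.

Let $d,C\ge1$ be integers and let $M\ge3$. Consider a system
\begin{equation}\label{eq:system}
dw/dt=Aw+\beta,\qquad w=(w_1,\dots,w_d),
\end{equation}
where the matrix $A$ and the vector $\beta$ have entries in $\Q(t)$. Let $\mathcal N$ be a set of integers in $[-M,M]$ which are not poles of these entries. For each $c\in\mathcal N$, let $w_c\in\Q[[T]]^d$, where $T=t-c$, be a solution with the following properties.
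\begin{enumerate}[(a)]
\item The components of $w_c$ are algebraically independent over $\Q(t)$.
\item For every $n\ge1$ there is a positive integer $D\le M^{Cn}$ such that the coefficients of $1,T,\dots,T^{n-1}$ in $Dw_c$ are integers of absolute value at most $M^{Cn}$.
\end{enumerate}
For each prime $p$, let $R_p\in\F_p[t,w]$ be a non-zero polynomial of degree at most $Cp$ in $t$ and of total degree at most $C$ in $w$. Let $\mathcal P_c$ be the set of primes $p$ such that $w_c$ is $p$-integral modulo $T^p$ and $R_p(t,w_c)=0$ in $\F_p[T]/(T^p)$.

\begin{theorem}\label{thm:sieve}
Let $0<\delta\le1$. For all sufficiently large $X$,
\[
\#\{c\in\mathcal N:\theta(\mathcal P_c,X)\ge\delta X\}\ll(\delta^{-2}\log M)^{d+2},
\]
with an implied constant depending only on $d$ and $C$.
\end{theorem}

\begin{proof}
Put $C_1=C(2d+1)$ and
\[
J=\lfloor32(C+5)C_1\delta^{-2}\log M\rfloor+1,\qquad\mu=\binom{J+d}{d},\qquad n=\left\lceil\frac{8C_1X}{\delta J^2}\right\rceil.
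\]
We suppose that there are $N=3J^2\mu$ integers $c$ with $\theta(\mathcal P_c,X)\ge\delta X$, and derive a contradiction for large $X$. Note that $J$ and $N$ stay fixed while $n\to\infty$ with $X$.

For a polynomial $F(t,Z,w)$, put $\ev_cF=F(t,c,w_c)$. We form a matrix whose columns are indexed by the $r=J^2n\mu$ monomials
\[
F=t^iZ^lw^\alpha\qquad(0\le i<Jn,\ \ 0\le l<J,\ \ |\alpha|\le J).
\]
Its rows are indexed by the pairs $(c,s)$, where $c$ is one of our $N$ integers and $0\le s<n$. The entry is the coefficient of $T^s$ in $D^J\ev_cF$, with $D$ as in (b). By (b), it is an integer of absolute value at most $M^{(C+4)Jn}$.

We claim that this matrix has rank $r$ when $n$ is large. The argument is a form of Shidlovskii's lemma~\cite{Shi}, with one solution at each point. If the claim fails, some non-zero combination $F$ of the monomials has $\ev_cF=O(T^n)$ for all $N$ values of $c$. Let $\Delta$ be the least common denominator of the entries of $A$ and $\beta$, and put
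\[
\nabla=\frac{\partial}{\partial t}+\sum_{k=1}^d(Aw+\beta)_k\frac{\partial}{\partial w_k},\qquad F_i=(\Delta\nabla)^iF.
\]
Then $\ev_c\circ\nabla=\frac d{dt}\circ\ev_c$. The $F_i$ lie in the $\Q(t)$-space spanned by the $J\mu$ monomials $Z^lw^\alpha$. They span a $\nabla$-stable subspace $S$, with basis $F_0,\dots,F_{m-1}$ for some $m\le J\mu$. Let $\Phi\in\Q[t]$ be a non-zero $m\times m$ minor of the coefficient matrix of this basis. Its degree is at most $J^2\mu n+O(1)$, where $O(1)$ is independent of $n$.

By (a), we have $\ev_cF\ne0$ unless $Z-c$ divides $F$, hence for at least $N-J$ of our integers. Fix one of these, and let $G_1,\dots,G_m$ be a basis of the module of elements of $S$ whose coefficients are regular at $c$. This module is $\nabla$-stable, so the series $\ev_cG_k$ solve a homogeneous linear system which is regular at $c$. They are not all zero, and so one of them is a unit of $\Q[[T]]$. Write $F_i=\sum_kq_{ik}G_k$. Since $\ev_cF_i=O(T^{n-m})$ for $i<m$, Cramer's rule shows that $\det(q_{ik})$ vanishes at $c$ to order at least $n-m$. The same is then true of $\Phi$. Thus
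\[
(N-J)(n-J\mu)\le J^2\mu n+O(1),
\]
which is false for large $n$. This proves the claim.

Choose a non-zero $r\times r$ minor $\Lambda$. The bound on the entries gives, for large $X$,
\begin{equation}\label{eq:upper}
\log|\Lambda|\le(C+5)\,rJn\log M\le16(C+5)C_1\frac{rX\log M}{\delta J}<\frac{\delta rX}2.
\end{equation}

Now let $p>n$ be a prime, and consider the rows $(c,s)$ with $p\in\mathcal P_c$. In $\F_p[T]/(T^n)$ we have $c=t^p$. So, modulo $p$, the entries of these rows are unchanged if we replace $t^iZ^lw^\alpha$ by $t^{i+pl}w^\alpha$. The rows thereby become linear forms on
\[
\{F\in\F_p[t,w]:\deg_tF<2pJ,\ \deg_wF\le J\},
\]
and they vanish on the multiples of $R_p$. Their rank modulo $p$ is therefore at most
\[
2pJ\mu-(2J-C)p\binom{J-C+d}{d}\le C_1p\mu,
\]
where we used $\binom{J-C+d}{d}\ge(1-Cd/J)\mu$. Hence, if $r_p$ of these rows occur in $\Lambda$, then $\ord_p\Lambda\ge r_p-C_1p\mu$.

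Each row of $\Lambda$ belongs to some $c$ with $\theta(\mathcal P_c,X)\ge\delta X$. Summing over $n<p\le X$ and using Chebyshev's bound $\sum_{p\le Y}\log p\le2Y$, we obtain
\[
\log|\Lambda|\ge r(\delta X-2n)-2C_1\mu X^2.
\]
Our choices of $J$ and $n$ give $2n\le\delta X/4$ and $2C_1\mu X^2\le\delta rX/4$. Thus $\log|\Lambda|\ge\delta rX/2$, contrary to~\eqref{eq:upper}.
\end{proof}

\section{Variations of the curve, Manin and Cartier}

Let $M\ge3$, and let $a,b,2e,g\in\Z[t]$ have degree at most $2$ and coefficients of absolute value at most $M$. We write $f_t$, $y_t$, $E_t$ and $\omega_j(t)$ for the corresponding objects of Section~2, and put
\[
\Delta=32\,e\,g\disc f_t\in\Z[t].
\]
We assume that $\Delta\ne0$, that $j(E_t)$ is not constant, and that $P$ has infinite order on the generic fibre. Throughout this section $c$ is an integer with $|c|\le M$ and $\Delta(c)\ne0$, and $N_p$ and the $\xi_j$ refer to $E_c$. Implied constants are absolute unless indicated.

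\begin{proposition}\label{prop:line}
Fix an element $\kappa_p\in\F_p$ for every prime $p$, and fix one of the two congruences
\begin{equation}\label{eq:two}
\xi_0+\tfrac12\xi_1\xi_2+\tfrac1p\log_pg(c)\equiv\kappa_p,\qquad\qquad\xi_1\equiv\kappa_p\pmod p.
\end{equation}
Let $\mathcal B_c$ be the set of primes $p\nmid6\Delta(c)N_p$ for which it holds. For $0<\delta\le1$, the number of $c$ for which $\mathcal B_c$ has lower density greater than $\delta$ is $O_\delta(M^{1/2}(\log M)^6)$.
\end{proposition}

To apply Theorem~\ref{thm:sieve} we need power series attached to $c$. With $T=t-c$, the expansion
\begin{equation}\label{eq:expand}
\frac1{y_t}=\sum_{k\ge0}\binom{-1/2}{k}\frac{(f_t-f_c)^k}{y_c^{2k+1}}
\end{equation}
turns $\omega_j(t)$ into a power series in $T$ whose coefficients lie in the space $\Omega$ of $E_c$. Define $u_j,v_j\in\Q[[T]]$ by
\[
[\omega_j(t)]=(*,*,u_j,v_j)\qquad(j=0,1,2),
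\]
and put
\[
\lambda=\log\frac{g(t)}{g(c)},\qquad w_0=v_0+\lambda,\qquad w_c=(w_0,u_1,u_2,v_1,v_2).
\]
The following lemma collects what we need about these series. Its first part is a variant of Kedlaya's reduction lemma~\cite{Ked}.

\begin{lemma}\label{lem:main}
\begin{enumerate}[$1)$]
\item Let $\ell\nmid2\Delta(c)$ be a prime, and let $q\in\Z_\ell[x]$ have degree at most $3k+2$. Then $\lcm(1,\dots,2k)\,[q\,dx/(xy_c^{2k+1})]\in\Z_\ell^4$.

\item The vector $w_c$ solves a system~\eqref{eq:system} which is independent of $c$ and has poles only at zeros of $\Delta$. It satisfies {\rm(b)} with an absolute constant $C$. Moreover,
\begin{equation}\label{eq:legendre}
2u_0=u_2v_1-u_1v_2.
\end{equation}

\item Let $h$ be an integer such that $\Delta(t)$ and $\Delta(t+h)$ are coprime and $\Delta(c+h)\ne0$. Then the ten components of $w_c(t)$ and $w_{c+h}(t+h)$ are algebraically independent over $\C(t)$.

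\item For every sufficiently large prime $p$ there are rational functions
\[
A_j,\ B_{ij},\ K_{ik}\in\F_p[t,1/\Delta]\qquad(j=0,1,2;\ \ i=2,3;\ \ k=0,1),
\]
of degree $O(p)$ and independent of $c$, with the following property. Suppose that $p\nmid\Delta(c)N_p$. Then $\xi_0,\xi_1,\xi_2\in\Z_p$, and $w_c$ is $p$-integral modulo $T^p$. Put
\[
z=\frac{t^p-c}p\in\Z_p[T]/(T^p),\qquad\nu_k=K_{2k}\xi_2+K_{3k}.
\]
Then in $\F_p[T]/(T^p)$ we have, for $j=0,1,2$,
\begin{equation}\label{eq:cartier}
(\xi_0+z\nu_0)\delta_{0j}+(\xi_1+z\nu_1)A_j+\xi_2(B_{2j}-u_j)=v_j-B_{3j},
\end{equation}
where $\delta_{0j}$ is Kronecker's symbol, and $\mathcal D=A_1(B_{22}-u_2)-A_2(B_{21}-u_1)$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $f=f_c$ and $y=y_c$. A prime denotes $d/dx$ and a dot denotes $d/dt$.

1) After subtracting an $\ell$-integral multiple of $\omega_0$, we have a form $\alpha=q^*dx/y^{2k+1}$ with $q^*\in\Z_\ell[x]$ and $\deg q^*\le3k+1$. Over an unramified extension of $\Z_\ell$ which splits $f$, the form $\alpha$ has at each root of $f$ an expansion $\sum_{i\ge-k}c_iy^{2i}dy$ with integral $c_i$. Integrate the polar parts term by term. By the Chinese remainder theorem modulo $f^k$, there is a unique polynomial $r$ of degree less than $3k$ such that $G=r/y^{2k-1}$ has the resulting polar parts, and $\lcm(1,\dots,2k)\,r$ is integral. The odd form $\alpha-dG$ is regular except for a pole of order at most two at $O$, so it equals $\alpha_1\omega_1+\alpha_2\omega_2$. Finally
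\[
(\alpha_1+\alpha_2x)f^k=q^*-r'f+(k-\tfrac12)rf',\qquad G(P)=r(0)/e(c)^{2k-1},
\]
and $f$ is monic. This proves 1).

For $k=1$ the same computation can be made with indeterminate $a,b,e$. It shows that, for $\deg q\le5$, the coordinates of $q\,dx/(xy^3)$ are linear in $q$, with coefficients given by universal elements of $\Q[a,b,e,1/(e\disc f)]$.

2) The form $\dot\omega_j(t)$ has no residue and is of the type just considered. Hence
\[
\dot\omega_j=C_{1j}\omega_1+C_{2j}\omega_2+dG_j,\qquad C_{3j}:=G_j(P),
\]
with $C_{ij}\in\Q[t,1/\Delta]$. Consider the system
\begin{equation}\label{eq:GM}
\dot s_j=C_{1j}s_1+C_{2j}s_2+C_{3j}s_3\quad(j=0,1,2),\qquad\dot s_3=0.
\end{equation}
For each $i$, the $i$th coordinates of the $[\omega_j(t)]$ form a solution, with $s_3=0$ if $i\le2$ and $s_3=1$ if $i=3$. In particular $u=(u_0,u_1,u_2,0)$ and $v=(v_0,v_1,v_2,1)$ are the solutions with initial values $(0,0,1,0)$ and $(0,0,0,1)$. Together with $\dot\lambda=\dot g/g$, this gives the system for $w_c$.

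For an absolute constant $k_0$, multiplication of~\eqref{eq:GM} by $k_0\Delta^{k_0}$ gives a system over $\Z[t]$, of bounded degree and with coefficients of size $M^{O(1)}$. Put $L=k_0\Delta(c)^{k_0}$. By the recurrence for Taylor coefficients, the coefficient of $T^m$ in any of these four solutions has size $M^{O(m)}$, and becomes an integer when multiplied by $m!L^m$. At a prime dividing $L$, its denominator therefore divides $L^{2m}$. At any other prime it divides $\lcm(1,\dots,2m)$, by 1) and~\eqref{eq:expand}. The coefficient of $T^m$ in $\lambda$ has size $M^{O(m)}$ and denominator dividing $m\,g(c)^m$. This proves (b). It also shows that all these series are $p$-integral modulo $T^p$ when $p\nmid L$.

To prove~\eqref{eq:legendre}, we show that
\[
W(s,\tilde s)=2(s_0\tilde s_3-s_3\tilde s_0)+s_1\tilde s_2-s_2\tilde s_1
\]
is constant for any two solutions of~\eqref{eq:GM}. Over $\C$, write $x=\wp(\phi)-a/3$ and $2y=d\wp/d\phi$, let $\phi_0$ correspond to $P$, and let $\zeta$ be the odd primitive of $-x\,d\phi$. Then
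\[
\omega_0=\bigl(\zeta(\phi-\phi_0)-\zeta(\phi+\phi_0)+2\zeta(\phi_0)\bigr)d\phi,\qquad\omega_1=2\,d\phi,\qquad\omega_2=-2\,d\zeta.
\]
The residue at $P$ gives the solution $\mathbf e=(1,0,0,0)$. A closed path with period $\varpi$ and quasi-period $\eta$ gives the solution
\[
\bigl(2\zeta(\phi_0)\varpi-2\eta\phi_0+2\pi ik,\ 2\varpi,\ -2\eta,\ 0\bigr)\qquad(k\in\Z).
\]
The constant term at $P$ of the odd primitive gives $(*,2\phi_0,-2\zeta(\phi_0),1)$. These solutions span all the others. The form $W$ is constant on each pair of them, by Legendre's relation for two closed paths and by inspection otherwise. Evaluating at $t=c$ gives $W(u,v)=0$, which is~\eqref{eq:legendre}.

3) The monodromy group $\Gamma$ of~\eqref{eq:GM} preserves $W$ and fixes $\mathbf e$. It therefore lies in the stabilizer $\mathcal J$ of $\mathbf e$ in $\mathrm{Sp}(W)$, which is the semidirect product of $\mathrm{SL}_2$ and a Heisenberg group. The quotient $\mathrm{SL}_2\ltimes\mathbb G_a^2$ of $\mathcal J$ by its centre acts on the solutions modulo $\C\mathbf e$, that is, on $H_1(E_t,\{\pm P\};\C)$. Since $j(E_t)$ is not constant and $P$ has infinite order, the image of $\Gamma$ in this quotient is Zariski dense. This is Manin's theorem of the kernel in its monodromy form~\cite{Man,And}. Commutators in the Heisenberg group generate its centre, so $\Gamma$ is Zariski dense in $\mathcal J$. As $\mathcal J$ is perfect, $[\Gamma,\Gamma]$ is dense too.

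By Witt's theorem, $\mathcal J$ acts transitively on the pairs of solutions $(u,v)$ with $u_3=0$, $u\notin\C\mathbf e$, $v_3=1$ and $W(u,v)=0$. At a fixed regular point, the values $(v_0,u_1,u_2,v_1,v_2)$ of such pairs fill the dense subset $(u_1,u_2)\ne(0,0)$ of $\C^5$.

The system~\eqref{eq:GM} and its translate by $h$ have no common finite singularity. A small loop around a singularity of one acts trivially on the other, so their joint monodromy group is $\Gamma\times\Gamma$. Commutators of loops fix the two logarithms $\lambda$, and generate a group whose image is dense in $\mathcal J\times\mathcal J$. A polynomial relation among the ten functions, continued along these loops, would hold on a dense subset of $\C^{10}$ for every $t$ near $c$. It is therefore trivial.

4) Let $\varphi$ be the overconvergent lift of Frobenius on $E_c\setminus\{y=0,\infty\}$ with $\varphi^*x=x^p$. It fixes $P$. Let $U$ be the trace along $\varphi$ on differential forms. Then $U\varphi^*=p$, and on expansions at $P$,
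\[
U\Bigl(\sum_mc_mx^m\frac{dx}x\Bigr)=\sum_mc_{pm}x^m\frac{dx}x.
\]
We claim that
\begin{equation}\label{eq:eigen}
I(U\alpha)=p\,I(\alpha)\qquad(\alpha\in\Omega),
\end{equation}
where $I$ is extended to overconvergent odd forms. The odd Monsky--Washnitzer cohomology has basis $\omega_1,\omega_2$, and $\varphi^*$ is bijective on it~\cite{Ked}. After matching residues, we may thus write $\alpha=\varphi^*\beta+dG$, with $\beta$ in the span of the $\omega_j$ and $G$ odd, overconvergent and regular at $P$. Coleman integration commutes with $\varphi^*$ \cite{Col}, and $\varphi^*$ preserves constant terms at $P$. So $I(\alpha)=I(\beta)+G(P)$. Also $U\alpha=p\beta+d(\operatorname{Tr}_\varphi G)$ and $(\operatorname{Tr}_\varphi G)(P)=pG(P)$. This proves~\eqref{eq:eigen}.

We now work over $\mathcal R=\Z_p[T]/(T^p)$, where $t^p=c+pz$. Then $f_t(x)^p=f(x^p)+pH(x)$, with $H\in\mathcal R[x]$ of degree less than $3p$. Expanding at $P$, we have
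\[
\frac1{y_t}=\frac{f_t^{(p-1)/2}}{y(x^p)}\Bigl(1+\frac{pH}{f(x^p)}\Bigr)^{-1/2}.
\]
Let $n_0=e(t)$, $n_1=x$ and $n_2=x^2$. Define $Q_{jk}\in\mathcal R[x]$ by
\[
U\bigl(n_jf_t^{(p-1)/2}H^k\,dx/x\bigr)=Q_{jk}\,dx/x,
\]
so that $\deg Q_{jk}\le3k+1$. Since $U(F(x^p)\alpha)=F(x)U\alpha$, we obtain
\[
U\omega_j(t)=\sum_{k\ge0}\binom{-1/2}{k}p^k\frac{Q_{jk}\,dx}{xy^{2k+1}}.
\]
By 1), the coordinates of the terms converge, and those with $k\ge2$ are divisible by $p^2$. The term $k=0$ is a combination of $\omega_0$ and $\omega_1$. Modulo $p$, its coefficients are $\delta_{0j}$ and a polynomial $A_j(t)$ of degree $O(p)$. Therefore
\begin{equation}\label{eq:shape}
[U\omega_j(t)]=(V_{0j},V_{1j},pV_{2j},pV_{3j}),\qquad V_{ij}\in\mathcal R,
\end{equation}
where $V_{0j}\equiv\delta_{0j}$ and $V_{1j}\equiv A_j$, while $V_{2j}$ and $V_{3j}$ are congruent to the last two coordinates of $-\frac12Q_{j1}\,dx/(xy^3)$.

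Let $\dot f$ denote $\partial f_t/\partial t$ at $t=c$. Then
\[
H\equiv H_0+z\dot f(x^p)\pmod p,\qquad H_0=\frac{f_t(x)^p-f_{t^p}(x^p)}p.
\]
The polynomial $H_0\in\Z_p[t,x]$ is independent of $c$ and has degree $O(p)$ in $t$. Hence $Q_{j1}\equiv Q_{j1}^0+z\dot fQ_{j0}$, where $Q_{j1}^0$ has the same two properties. Let $B_{ij}$ and $K_{ik}$ be the $i$th coordinates of $-\frac12Q_{j1}^0\,dx/(xy^3)$ and of $-\frac12(\dot f/f)\omega_k$, respectively. They are given by the universal formulas at the end of 1), in which we may replace $c$ by $t^p$ modulo $p$. They thus become elements of $\F_p[t,1/\Delta]$ of degree $O(p)$, independent of $c$, and
\begin{equation}\label{eq:V}
V_{ij}\equiv B_{ij}+z(K_{i0}\delta_{0j}+K_{i1}A_j)\pmod p\qquad(i=2,3).
\end{equation}

Apply~\eqref{eq:eigen} to $\omega_j(t)$ and divide by $p$. By~\eqref{eq:shape},
\begin{equation}\label{eq:exact}
\xi_0V_{0j}+\xi_1V_{1j}+\xi_2V_{2j}+V_{3j}=I(\omega_j(t)).
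\end{equation}
At $T=0$ the right-hand side is $p\xi_0$, $p\xi_1$ or $\xi_2$, so this is a linear system over $\Z_p$ for $\xi_0,\xi_1,\xi_2$. Its determinant is $p^{-1}\det(U-p)$, with $U$ acting on the span of the $\omega_j$ modulo exact forms. Now $U$ preserves residues, and on the span of $\omega_1,\omega_2$ it has the characteristic polynomial of Frobenius. So the determinant is $(1-p)N_p$, a unit, and the $\xi_j$ lie in $\Z_p$.

It follows that $I(\omega_j(t))\equiv\xi_2u_j+v_j\pmod p$. Substituting this and~\eqref{eq:V} in~\eqref{eq:exact} gives~\eqref{eq:cartier}. Finally, the terms in $z$ cancel in the determinant just computed, so the value of $\mathcal D$ at $T=0$ is $N_p$ modulo $p$.
\end{proof}

The congruences~\eqref{eq:cartier} involve $z$, whose constant term $(c^p-c)/p$ is not under our control. We remove it by comparing two fibres.

\begin{proof}[Proof of Proposition~\ref{prop:line}]
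We may ignore finitely many primes. Let $p$ belong to some $\mathcal B_c$, and regard $w=(w_0,u_1,u_2,v_1,v_2)$ as indeterminates over $\F_p(t)$. Then $\mathcal D$ is a non-zero polynomial in $u_1,u_2$. Solving~\eqref{eq:cartier} for $j=1,2$, we get
\[
\xi_1+z\nu_1=X_1(t,w_c),\qquad\xi_2=X_2(t,w_c),
\]
where $(X_1,X_2)$ arises from $(v_1,v_2)$ by an invertible affine substitution over $\F_p(t,u_1,u_2)$. The case $j=0$, with~\eqref{eq:legendre}, expresses $\xi_0+z\nu_0-v_0$ as a rational function of $t,u_1,u_2,v_1,v_2$.

Next, put $g_1=(g(t)^p-g(t^p))/p\in\Z[t]$. Modulo $p^2$ in $\mathcal R$, we have both
\[
g(t)^p\equiv g(c)+p\bigl(g_1+z\dot g(c)\bigr)\quad\text{and}\quad g(t)^p\equiv g(c)\bigl(1-\log_pg(c)+p\lambda\bigr).
\]
Hence
\[
\tfrac1p\log_pg(c)\equiv\lambda-\frac{g_1(t)+z\dot g(t^p)}{g(t^p)}\pmod p.
\]

Combining these expressions, either congruence in~\eqref{eq:two} takes the form
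\begin{equation}\label{eq:single}
\Theta(t,w_c)=z\,\Xi(t,w_c)\quad\text{in }\F_p[T]/(T^p),
\end{equation}
where $\Theta$ and $\Xi$ are independent of $c$. For the first congruence,
\[
\Theta\in w_0+\F_p(t,u_1,u_2,v_1,v_2),\qquad\Xi=\nu_0+\tfrac12\nu_1X_2+\dot g(t^p)/g(t^p),
\]
with $\nu_k=K_{2k}X_2+K_{3k}$. For the second, $\Theta=X_1-\kappa_p$ and $\Xi=\nu_1$. In both cases
\begin{equation}\label{eq:nontrivial}
\Xi\in\F_p(t)[X_2],\qquad\Theta\notin\F_p(t)(X_2).
\end{equation}
Both functions have degree $O(p)$ in $t$ and $O(1)$ in $w$, and their denominators are products of powers of $\Delta$ and $\mathcal D$.

Let $h$ be as in Lemma~\ref{lem:main}~3), and suppose that $p\in\mathcal B_c\cap\mathcal B_{c+h}$. The value of $z$ for $c+h$, as a series in $t+h$, exceeds its value for $c$ by
\[
L_h(t)=\frac{(t+h)^p-t^p-h}p\in\Z[t],
\]
which does not depend on $c$. Let $\tilde w$ be five more indeterminates, and write $\tilde\Theta=\Theta(t+h,\tilde w)$ and $\tilde\Xi=\Xi(t+h,\tilde w)$. By~\eqref{eq:single}, the pair $(w_c(t),w_{c+h}(t+h))$ satisfies
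\[
\tilde\Theta\,\Xi-\Theta\,\tilde\Xi-L_h\,\Xi\,\tilde\Xi=0.
\]
If $\Xi\ne0$, the left-hand side is a non-zero rational function, because $\Theta/\Xi\notin\F_p(t)$ by~\eqref{eq:nontrivial} and the two sets of variables are disjoint. If $\Xi=0$, we use the relation $\Theta=0$ instead. Clearing denominators gives a polynomial $R_p$ as in Section~3, with $d=10$ and an absolute constant $C$. (For the other primes take $R_p=1$.) By Lemma~\ref{lem:main} and Theorem~\ref{thm:sieve}, for all large $X$,
\begin{equation}\label{eq:pairs}
\#\{c:\theta(\mathcal B_c\cap\mathcal B_{c+h},X)\ge\delta^2X/4\}\ll_\delta(\log M)^{12}.
\end{equation}

Let $\mathcal E$ be the set of $c$ to be counted, and take $X$ so large that $\theta(\mathcal B_c,X)\ge\delta X$ for all $c\in\mathcal E$. By the Cauchy--Schwarz inequality,
\[
\sum_{c,\tilde c\in\mathcal E}\theta(\mathcal B_c\cap\mathcal B_{\tilde c},X)\ge\tfrac12\delta^2|\mathcal E|^2X.
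\]
Each term is at most $2X$, so at least $\delta^2|\mathcal E|^2/8$ terms are at least $\delta^2X/4$. There are $O(1)$ differences $h=\tilde c-c$ for which $\Delta(t)$ and $\Delta(t+h)$ have a common root, and they account for $O(|\mathcal E|)$ terms. To each of the other $O(M)$ differences we apply~\eqref{eq:pairs}. Thus $|\mathcal E|^2\ll_\delta|\mathcal E|+M(\log M)^{12}$, as required.
\end{proof}

\section{From fibres to curves, Serre and Tao--Ziegler}\label{sec:count}

For a curve without complex multiplication, the primes which are supersingular or divide $N_p$ have density zero, by Serre~\cite{Ser}. Hence \eqref{eq:wieferich} and~\eqref{eq:schneider} apply to a set of primes of density one. In both proofs we may assume that $\delta<1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the marked curves of height at most $M^3$, so that $|a|\le M^{1/2}$, $|2e|\le M^{3/4}$ and $|b|\le M$. Fix $a$ and $e$, and take the family with $b=t$ and $g=1$. Its discriminant is cubic in $t$, and
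\[
j(E_t)-1728=64(2a^3-9at+27e^2)^2/\disc f_t.
\]
This is non-zero and vanishes at infinity, so $j$ is not constant. We have $x(2P)=(t/2e)^2-a$. At a zero of this polynomial, $3P$ is a non-zero point of the formal group, which is torsion-free in residue characteristic $0$. So $P$ has infinite order, and Proposition~\ref{prop:line} applies. We discard the $O(1)$ integers $b$ for which the curve has complex multiplication or $P$ is torsion.

The second congruence in~\eqref{eq:two}, with $\kappa_p=0$, shows that $\mathcal W(E)$ has upper density at least $1-\delta$ for all but $O_\delta(M^{1/2}(\log M)^6)$ values of $b$. Summing over $a$ and $e$ proves the assertion for $\mathcal W(E)$.

For $\mathcal H(E)$, let $\varepsilon>0$. If $Y$ is large, the proportion of curves for which $\gcd(2e,b)$ has a prime factor greater than $Y$ is eventually less than $\varepsilon$. If $Y'$ is then large, the same holds for the curves with $\ord_\ell(16\disc f)>Y'$ for some prime $\ell\le Y$. On the remaining curves, $\rho$ lies in a finite set which is independent of $M$. For each $\rho$ in this set we use the first congruence in~\eqref{eq:two}, with
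\[
\kappa_p=-\tfrac1p\log_p(4e^2/\rho^4)\qquad(p\text{ large}).
\]
By~\eqref{eq:schneider}, for each pair $(a,e)$ only $O_{\delta,\varepsilon}(M^{1/2}(\log M)^6)$ of the remaining values of $b$ are exceptional. Letting $M\to\infty$ and then $\varepsilon\to0$ finishes the proof.
\end{proof}

For Theorem~\ref{thm:rankone} we fix the rank by a descent on curves whose odd bad primes form a polynomial progression. This device is due to Zywina~\cite{Zyw}, who used it to produce curves of rank two.

\begin{lemma}\label{lem:descent}
Let $n$ be even and positive. Suppose that $c$, $q=c+2n^2$ and $r=c-16n^2$ are primes, and that $c\equiv3\pmod8$. Then the curve~\eqref{eq:rankone} has rank one and no complex multiplication, $P$ has infinite order, and $\rho^4=c$.
\end{lemma}

\begin{proof}
We have $\disc f=4c^3q^2r$. The reduction at $q$ is multiplicative, so there is no complex multiplication. The coordinate $x(2P)=(4n^2-c)^2/(4n)^2$ is not an integer, so $P$ has infinite order and $d(2P)=4n$. The point $P$ is singular only modulo $c$, and $2P$ is non-singular there. As $\psi_2(P)=4nc$, we get $\rho^4=c$.

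After a translation, the curve and its $2$-isogenous curve are
\[
E\colon\ y^2=x(x^2-3cx+2cq),\qquad E'\colon\ y^2=x(x^2+6cx+cr).
\]
Let $S$ and $S'$ be the groups of classes in $\Q^\times/\Q^{\times2}$ of the $x$-coordinates of their rational points, with the usual conventions at $O$ and $(0,0)$. Then $2^{\operatorname{rank}E(\Q)}=|S||S'|/4$ \cite[Chapter~III]{ST}.

We use two facts about a curve $y^2=x(x^2+Ax+B)$ over $\Q_\ell$, with $\ell$ odd. Both follow by comparing valuations. If $\ell\mid A$ and $\ord_\ell B=1$, then $x$ lies in the square class of $1$ or of $B$. If $\ell\nmid B$ and $\ord_\ell(A^2-4B)=1$, then $x$ is a square.

On $E$ we have $x\ge0$, so $S\subset\langle2,c,q\rangle$. The first fact at $c$ excludes $2$, and hence $|S|\le4$. The group $S'$ lies in $\langle-1,c,r\rangle$ and contains $cr$. Since $q\equiv3\pmod8$, both $-1$ and $-c\equiv2n^2$ are non-residues modulo $q$, and the second fact excludes $-1$ and $-c$. Since $r\equiv-16n^2$ is a non-residue modulo $c$, the first fact excludes $c$. Thus $|S'|=2$, and the rank is at most one.
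\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
For even $n>0$, take the family
\[
a=0,\qquad b=t(4n^2-t),\qquad e=2nt,\qquad g=t.
\]
It has a multiplicative fibre at $t=-2n^2$, so $j$ is not constant. The formula for $x(2P)$ shows that $P$ has infinite order on some fibres, hence on the generic one. We use the first congruence in~\eqref{eq:two} with $\kappa_p=-\frac1p\log_p(16n^2)$, and call $c$ \emph{$n$-exceptional} if $\Delta(c)\ne0$ and $\mathcal B_c$ has lower density greater than $\delta$.

Let $\mathcal X$ be the set of positive integers $c$ which are $n$-exceptional for some even $n\le2c^{1/4}$. Proposition~\ref{prop:line} is uniform in $n$, so
\[
|\mathcal X\cap[1,M]|\ll_\delta M^{3/4}(\log M)^6.
\]
Hence the set $\mathcal S$ of primes $c\equiv3\pmod8$ outside $\mathcal X$ has positive density.

Tao and Ziegler \cite[Theorem~1.3 and Remark~1.4]{TZ} proved that, for $\varepsilon>0$ and integer polynomials $P_i$ with $P_i(0)=0$, any set of primes of positive upper density contains infinitely many progressions $(c+P_i(m))_i$ with $0<m<c^\varepsilon$. So there are infinitely many pairs $(c,m)$ with $0<m<c^{1/4}$ and
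\[
c,\quad c+8m^2,\quad c-64m^2\ \in\ \mathcal S.
\]
Put $n=2m$. Lemma~\ref{lem:descent} applies, and gives $4e^2/\rho^4=16n^2c$. Since $c$ is not $n$-exceptional, \eqref{eq:schneider} shows that $\mathcal H(E)$ has upper density at least $1-\delta$. The primes $q$ of multiplicative reduction are unbounded, so infinitely many $j$-invariants occur. Finally, in rank one, $h_p(P)\ne0$ is exactly Schneider's conjecture at $p$.
\end{proof}

\begin{remark}
The method counts the exceptional curves without identifying them. For example, $\rho=1$ on the curves $y^2+y=x^3+cx$, so the conclusion of Theorem~\ref{thm:main} holds for all but $O_\delta(M^{1/2}(\log M)^6)$ of the integers $|c|\le M$. Yet we cannot prove it for any prescribed $c$. We have also not treated regulators of two or more points, and Schneider's conjecture at every ordinary prime of a single curve without complex multiplication and of positive rank remains open.
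\end{remark}

\end{document}
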